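# Families of isogenous Jacobians have at most $2g$ moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** The arithmetic geometric mean in genus $g\le3$ passes from a curve to a second curve with an isogenous Jacobian. We prove that in every genus a family of non-trivial isogenies between Jacobians has at most $2g$ moduli. This value is attained for $g=3,4$, and $2g-2$ is attained for every $g\ge2$. The previous general bound was of order $8g/3$. The proof compares the Ceresa cycles of the two curves by means of Hartogs' theorem on the symmetric product $C^{(g-3)}$.

## 1. Introduction

**1.1.** A step of Gauss's arithmetic geometric mean (AGM) is an isogeny of elliptic curves. Richelot found the analogous step in genus 2. Donagi and Livné [DL] found it in genus 3, where Lehavi [Le] made it symmetric and explicit. Donagi and Livné also showed that the general curve of genus $g\ge4$ has no such step. Special curves do: Mestre [Me] constructed one on a $(g+1)$-dimensional family in every genus. This leaves a quantitative problem.

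**1.2. Question.** On how many moduli can a curve $C$ of genus $g$ depend, if a non-trivial quotient $\operatorname{Jac}(C)/L$ by a finite subgroup is again a Jacobian?

**1.3.** Call an isogeny $\operatorname{Jac}(C)\to\operatorname{Jac}(C')$ *trivial* if it equals $nf_*$ for an integer $n$ and an isomorphism $f:C\to C'$. Let $C$ be very general in an irreducible subvariety $Z\subset\mathcal M_g$, with $g\ge4$. All isogenies from $\operatorname{Jac}(C)$ to Jacobians are known to be trivial in the following cases:

- $Z=\mathcal M_g$, by Bardelli and Pirola [BP].
- $\dim Z>(8g-5)/3$, or $Z$ is a divisor and $g\ge5$, by Marcucci, Naranjo and Pirola [MNP].
- $Z$ contains the hyperelliptic locus, by Naranjo and Pirola [NP] and de Gaay Fortman and Schreieder [GS].

These results rest either on degenerations available in $Z$, or on the quadrics through $C$ together with a lower bound on its Clifford index. Our argument needs neither.

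**1.4. Notation.** We work over $\mathbb C$. The *number of moduli* of a family of curves over an irreducible variety $B$ is the dimension of the image of $B$ in $\mathcal M_g$.

**1.5. Theorem.** *Let $\mathcal C,\mathcal C'$ be families of smooth curves of genus $g\ge2$ over an irreducible variety $B$, and let $\varphi:\operatorname{Jac}(\mathcal C)\to\operatorname{Jac}(\mathcal C')$ be an isogeny over $B$. If $\mathcal C$ has more than $2g$ moduli, then $\varphi_b$ is trivial for every $b\in B$.*

No assumption is made on the degree of $\varphi$ or on the polarizations.

**1.6. Corollary.**

1. *Let $C$ be very general in any irreducible subvariety of $\mathcal M_g$ of dimension greater than $2g$, and let $L\subset \operatorname{Jac}(C)$ be a finite subgroup. Then $\operatorname{Jac}(C)/L$ is a Jacobian, even as an unpolarized variety, only if $L=\operatorname{Jac}(C)[n]$ for some $n$.*
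2. *Let $\mathcal C,\mathcal C'$ be families of smooth curves over a smooth irreducible variety, with isomorphic monodromy representations on $H^1(-,\mathbb C)$. If $\mathcal C$ has more than $2g$ moduli, then $C_b\cong C'_b$ for all $b$.*

**1.7.** Let $d(g)$ be the largest number of moduli of a family of non-trivial isogenies. If $\iota$ is a bielliptic involution, then $2+\iota_*$ is an isogeny with eigenvalues $1$ and $3$, so it is not trivial. Bielliptic curves have $2g-2$ moduli. Hence Question 1.2 is answered to within two:
$$2g-2\le d(g)\le 2g.$$
The AGM gives $d(3)=6$. Intersecting the Schottky divisor with a Hecke translate gives $d(4)=8$ (see [MNP]). The inequality $3g-3\le2g$ recovers the fact that genus 3 is the last with an AGM on all of $\mathcal M_g$.

We do not decide whether $2g-1$ or $2g$ occurs for large $g$. Nor do we claim that the bound is close to optimal if one also requires $C\not\cong C'$.

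**1.8.** The proof has four steps:

- The Ceresa cycles of $C$ and $C'$ give two functions on $B$. Both solve a system of differential equations that is written in terms of $C$ alone.
- In codimension at most $g-4$, every local solution extends to Teichmüller space, and is a combination of periods and iterated integrals (Theorem 3.6). This is the main new step.
- Monodromy forces the two Ceresa functions to be proportional modulo periods.
- Their derivatives then show that the two canonical curves coincide.

The Ceresa function is part of B. Harris's harmonic volume [Har], and its derivative was computed by Collino and Pirola [CP]. The middle steps are in the spirit of Nori's connectivity theorem [No] and of Hain's classification of normal functions over moduli spaces with level structure [Hai]. Expressing Koszul-type conditions through sections on symmetric products is an idea of Voisin [Vo].

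Section 2 collects background. In Section 3 we construct the system and its solutions, and in Section 4 we show that there are no other solutions. Section 5 proves Theorem 1.5 and Corollary 1.6.

## 2. Technical Background

Theorem 1.5 is empty for $g\le3$, so from now on $g\ge4$.

**2.1. Notation.** For a non-hyperelliptic curve $C$ with canonical bundle $K$, put
$$H=H_1(C,\mathbb C),\qquad V=H^0(K)\subset H^*,\qquad E=V^*,\qquad \mathfrak t=H^1(T_C)=H^0(2K)^*.$$
The intersection form identifies $H^*/V$ with $E$. Let $\Theta\in\Lambda^2H\subset H\otimes H$ be the symplectic element, and let $\Pi:H\to E$ be the period map. Riemann's relation says that $\Lambda^2\Pi(\Theta)=0$.

A class $\xi\in\mathfrak t$ acts as a map $V\to E$ by $(\xi\alpha)(\beta)=\xi(\alpha\beta)$. Up to a constant, this is the derivative of the Hodge filtration. We say that $\xi$ *kills* $\alpha$ if $\xi\alpha=0$. By Noether's theorem only $\xi=0$ kills all of $V$.

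A point $p\in C$, with a tangent vector chosen, defines evaluation functionals $p\in E$ and $\xi_p\in\mathfrak t$. They satisfy $\xi_p\alpha=\alpha(p)\,p$. Put $Q=(E\otimes\mathcal O_C)/K^{-1}$. Noether's theorem also gives $H^0(Q)=E$.

For an effective divisor $D$ put
$$W_D=H^0(K-D),\qquad \langle D\rangle=H^0(2K-D)^\perp=\ker\big(H^1(T_C)\to H^1(T_C(D))\big).$$
Every element of $\langle D\rangle$ kills $W_D$.

Over Teichmüller space $\mathcal T$ the space $H$ is constant. We trivialize $V$ and $E$ by means of $A$-periods. If $\xi$ kills $\alpha$, then all periods of $\alpha$ are stationary in the direction $\xi$.

A *base* is a connected locally closed complex submanifold $B\subset\mathcal T$ consisting of non-hyperelliptic curves. We write $k$ for its codimension and $T\subset\mathfrak t$ for its tangent space. Its conormal space $U=T^\perp\subset H^0(2K)$ has dimension $k$.

**2.2. Notation.** Here and in 2.3–2.5 the curve may be hyperelliptic. Suppose that $\xi$ kills two independent forms $\alpha,\beta$. They lift to sections $\tilde\alpha,\tilde\beta$ of the extension
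$$0\to\mathcal O\to\mathcal N_\xi\to K\to0$$
defined by $\xi$. The *adjoint form* is $a_\xi(\alpha,\beta)=\tilde\alpha\wedge\tilde\beta\in H^0(K)$. It is defined modulo the pencil $W=\mathbb C\alpha+\mathbb C\beta$.

**2.3. Lemma** ([CP], Theorem 1.1.8).

1. *If $\xi\in\langle D\rangle$ and $W\subset W_D$, then $a_\xi(\alpha,\beta)\in W$.*
2. *If $W$ has no base points and $a_\xi(\alpha,\beta)\in W$, then $\xi=0$.*

*Proof.* In the first case $K(-D)$ lifts to a subsheaf of $\mathcal N_\xi$, and we may take both lifts inside it. In the second case we adjust the lifts by constants so that $\tilde\alpha\wedge\tilde\beta=0$. They then generate a line bundle which splits the extension. ∎

**2.4. Notation.** Take a holomorphic family of curves over a small ball, with a section. Identify all the Jacobians with the real torus $H_1(C,\mathbb R)/H_1(C,\mathbb Z)$. The Ceresa cycle $C_b-(-1)_*C_b$ bounds a 3-chain varying continuously with $b$. Integrating constant 3-forms over this chain gives a smooth function
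$$F(b)\in\Lambda^3H=(\Lambda^3H^*)^*.$$
Its restriction to $\Lambda^3V$ is the *Ceresa function* $\Phi_{\mathcal C}$, with values in $\Lambda^3E$. It is holomorphic, by Griffiths' theorem on Abel–Jacobi maps.

Changing the chain adds a constant to $F$. Changing the section adds a function with values in $\Theta\wedge H$, which vanishes on $\Lambda^3V$.

**2.5. Lemma** (cf. [CP]). *Let $\xi$ be a holomorphic tangent vector to the ball, acting through its Kodaira–Spencer class.*

1. *The derivative $\partial_\xi F$ vanishes on $\Lambda^3V$.*
2. *If $\xi$ kills $\alpha$ and $\beta$, then $(\partial_\xi F)(\alpha\wedge\beta\wedge\sigma)=\pm2\int_Ca_\xi(\alpha,\beta)\wedge\sigma$ for every $\sigma\in H^*$ orthogonal to $\alpha$ and $\beta$.*

*Proof.* Trivialize the family smoothly. Let $\dot u$ be the derivative along $\xi$ of the Abel map into the fixed real torus, and put $f_\alpha=\alpha(\dot u)$ for $\alpha\in H^*$. Representing classes by harmonic forms, we have
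$$(\partial_\xi F)(\alpha\wedge\beta\wedge\sigma)=\pm2\int_C\big(f_\alpha\,\beta\wedge\sigma-f_\beta\,\alpha\wedge\sigma+f_\sigma\,\alpha\wedge\beta\big).$$
The wedge of two holomorphic forms on $C$ is zero. This proves (1), and removes the last term in (2).

If $\xi$ kills $\alpha$, extend $\alpha$ to a holomorphic family of forms with periods stationary along $\xi$. The differential of its abelian integral on the total space gives a lift $\tilde\alpha$ to $\mathcal N_\xi$. The value of $\tilde\alpha$ on the lift of $\xi$ given by the trivialization is $f_\alpha$. Hence $f_\alpha\beta-f_\beta\alpha$ is the adjoint form, up to sign. ∎

In particular, $(\partial_\xi F)(\alpha\wedge\beta\wedge\sigma)$ vanishes for all such $\sigma$ if and only if $a_\xi(\alpha,\beta)\in W$.

The last two lemmas are standard.

**2.6. Lemma.** *Let a family of curves over a smooth irreducible variety be, locally, a base with $k\le g-2$. Then its monodromy on $H$ is irreducible.*

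*Proof.* By [De, 1.13], $H^*$ is a direct sum of complex variations of Hodge structure with irreducible local systems. Suppose that $H^*=H_1\oplus H_2$ with both summands non-zero. Put $V_1=V\cap H_1$ and $E_1=H_1/V_1\subset E$.

Exchanging the summands if necessary, we may assume $\dim V_1\ge\dim E_1$. Then $V_1$ and $E_1^\perp\subset V$ are both non-zero. Since $T$ maps $V_1$ into $E_1$, the product $V_1\cdot E_1^\perp$ lies in $U$. But this product has dimension at least
$$\dim V_1+\dim E_1^\perp-1\ge g-1>k.\qquad∎$$

**2.7. Lemma.** *Let $C\ne X$ be irreducible non-degenerate curves in $\mathbb P^r$, with $r\ge2$. The span of $r-1$ general points of $C$ does not meet $X$.*

*Proof.* This is clear for $r=2$. By induction it suffices to show, for $r\ge3$, that the projections of $C$ and $X$ from a general point of $C$ are distinct.

Otherwise a general secant $\overline{pq}$ of $C$ meets $X$ in a point $s$. By dimension, this secant moves in a one-parameter family of secants through $s$. The tangent lines to $C$ at $p$ and $q$ therefore lie in one tangent plane of a cone with vertex $s$. So any two tangent lines of $C$ meet, which forces $C$ to be planar [ACGH, III.1]. ∎

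## 3. The construction

**3.1. Definition.** Let $B$ be a base. A holomorphic function $\Phi:B\to\Lambda^3E$ is *admissible* if at every point of $B$, for every effective divisor $D$ and every $\xi\in T\cap\langle D\rangle$, the derivative $\partial_\xi\Phi$ vanishes on $\Lambda^3W_D$.

**3.2. Notation.** Let $\pi=\pi_1(C)$. On the universal cover of $C$, let $x$ be an Abel map with values in $E$, and let $y$ be a primitive of the $\Lambda^2E$-valued form $x\wedge dx$. Locally on $\mathcal T$ we choose both holomorphically in the curve. For $\gamma\in\pi$ we have
$$x\circ\gamma=x+\Pi(\gamma),\qquad y\circ\gamma=y+\Pi(\gamma)\wedge x+I(\gamma),\tag{1}$$
where $I(\gamma)\in\Lambda^2E$ is a double iterated integral. It follows that
$$I(\gamma\delta)=I(\gamma)+I(\delta)+\Pi(\gamma)\wedge\Pi(\delta).\tag{2}$$
Replacing $x$ by $x+x_0$ replaces $I(\gamma)$ by $I(\gamma)+2x_0\wedge\Pi(\gamma)$.

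Fix elements $\gamma_1,\dots,\gamma_{2g}\in\pi$ whose classes form a basis of integral homology. Extend $[\gamma_i]\mapsto I(\gamma_i)$ to a linear map $I:H\to\Lambda^2E$.

**3.3. Notation.** Let $\mathcal P$ be the space of *period functions* $\Lambda^3\Pi(c)$ on $\mathcal T$, with $c\in\Lambda^3H$ constant. Put
$$\mathfrak g=\operatorname{Sym}^2H\oplus\mathbb C\Theta\subset H\otimes H.$$
For $X=\sum h_i\otimes h_i'\in\mathfrak g$ define
$$\Phi_X=\sum\Pi(h_i)\wedge I(h_i').$$
Since $\sum\Pi(h_i)\wedge\Pi(h_i')=0$, this does not depend on the choice of $x$. It is therefore a holomorphic function on all of $\mathcal T$. By (2), a different choice of the $\gamma_i$ changes $\Phi_X$ by a period function.

Let $\mathcal S$ be the span of $\mathcal P$ and the functions $\Phi_X$. We also regard its elements as sections of the third exterior power of the dual Hodge bundle. In this way the mapping class group acts on $\mathcal P$ and $\mathcal S$, and the surjection $\mathfrak g\to\mathcal S/\mathcal P$ is equivariant.

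**3.4. Proposition.** *The elements of $\mathcal S$ are admissible on every base.*

*Proof.* Let $\xi\in\langle D\rangle$. Then $\xi$ lifts to a meromorphic vector field of the total space along $C$, whose polar part is vertical and bounded by $D$. Denote differentiation along this field by a dot.

For $\alpha\in W_D$, the component $\dot x_\alpha$ is holomorphic on the universal cover. By (1), its differential is a holomorphic form on $C$ with periods $\dot\Pi_\alpha$. The $A$-periods vanish, so $\dot x_\alpha$ is constant and $\dot\Pi_\alpha=0$. Changing $x$ by a translation depending on the curve, we arrange that $\dot x_\alpha=0$ for all $\alpha\in W_D$.

For $\alpha,\beta\in W_D$, differentiating $dy=x\wedge dx$ now shows that $\dot y_{\alpha\beta}$ is constant. Differentiating (1) gives $\dot I_{\alpha\beta}=0$. Thus $\Pi$ and $I$ are stationary on $W_D$, and so is every element of $\mathcal S$. ∎

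**3.5. Proposition.** *We have $\mathcal P\cong\Lambda^3H/(\Theta\wedge H)$ and $\mathcal S/\mathcal P\cong\mathfrak g$. In particular*
$$\dim\mathcal S=\binom{2g}3-2g+g(2g+1)+1=\frac{4g^3-g}3+1.$$

*Proof.* The kernel of $\Lambda^3H\to\mathcal P$ is a proper subspace which is invariant under $\mathrm{Sp}_{2g}(\mathbb Z)$ and contains $\Theta\wedge H$. Since $\Lambda^3H/(\Theta\wedge H)$ is irreducible, the first claim follows.

For the second we use Johnson's theorem [Jo]. For every $t\in\Lambda^3H_1(C,\mathbb Z)$ there is a pointed mapping class $f$, acting trivially on $H$, with the following property: the class of $f(\gamma)\gamma^{-1}\in[\pi,\pi]$ in $\Lambda^2H/\mathbb C\Theta$ is the contraction of $t$ with $[\gamma]$.

By (2), $I$ is a homomorphism on $[\pi,\pi]$, and $I([\gamma,\delta])=2\Pi(\gamma)\wedge\Pi(\delta)$. Hence $f$ fixes $\mathcal P$ and changes $\Phi_X$ by $\pm2\Lambda^3\Pi(X\cdot t)$. Here the intersection form identifies $\mathfrak g$ with the Lie algebra $\mathfrak{gsp}(H)$, which acts on $\Lambda^3H$ by derivations.

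If $\Phi_X\in\mathcal P$, then $X$ therefore acts as zero on $\Lambda^3H/(\Theta\wedge H)$. This representation is faithful, so $X=0$. ∎

**3.6. Theorem.** *Let $B$ be a base of codimension $k\le g-4$. Every admissible function on $B$ is the restriction of a unique element of $\mathcal S$.*

## 4. Analysis of the symmetric products

Fix a base $B$ with $k\le g-4$ and a point of $B$, corresponding to a curve $C$.

**4.1. Notation.** Put $R_0=\Lambda^3E$. For $j\ge1$ put
$$R_j=\{S\in\operatorname{Sym}^j\mathfrak t^*\otimes\Lambda^3E\ :\ p\wedge S(\xi_p,\,\cdot\,,\dots,\cdot\,)=0\text{ for all }p\in C\}.$$
Let $n=g-3$, and let $Y\subset C^{(n)}$ be the open set of divisors $D$ such that
$$h^0(D)=1,\qquad U\cap H^0(2K-D)=0.$$
For $D\in Y$ we have $\dim W_D=3$, $\dim\langle D\rangle=n$, and $T+\langle D\rangle=\mathfrak t$. If $S$ is a tensor with values in $\Lambda^3E$, we write $S_D$ for its restriction to $\Lambda^3W_D$.

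**4.2. Lemma.** *The complement of $Y$ in $C^{(n)}$ has codimension at least two. Restriction gives an isomorphism $\Lambda^3E\cong H^0(Y,\Lambda^3W^*)$, where $W$ is the bundle with fibers $W_D$.*

*Proof.* Since $C$ is not hyperelliptic, Martens' theorem [ACGH, IV.5] shows that the divisors with $h^0(D)\ge2$ form a set of dimension at most $n-2$. A divisor violating the second condition is contained in the divisor of a point of $\mathbb P(U)$. Such divisors form a set of dimension at most $k-1\le n-2$.

On $Y$ the codifferential of the Abel map identifies $(V\otimes\mathcal O)/W$ with $\Omega^1_Y$. So $\Lambda^3W^*\cong K_Y\otimes\det E$. By Hartogs' theorem and [Mac],
$$H^0(Y,K_Y)=H^0(C^{(n)},K_{C^{(n)}})=\Lambda^nV.$$
Finally, $\Lambda^nV\otimes\det E=\Lambda^3E$. ∎

**4.3. Proposition.** *Let $j\ge1$ and $S\in\operatorname{Sym}^jT^*\otimes\Lambda^3E$. Suppose that for every $D\in Y$, the contraction of $S_D$ with $T\cap\langle D\rangle$ is zero. Then $S$ is the restriction to $T$ of a unique element of $R_j$.*

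*Proof.* The tensor $S_D$ descends to
$$T/(T\cap\langle D\rangle)\cong\mathfrak t/\langle D\rangle.$$
So it has a unique extension $\tilde S_D\in\operatorname{Sym}^j\mathfrak t^*\otimes\Lambda^3W_D^*$ whose contraction with $\langle D\rangle$ is zero. This extension is holomorphic in $D\in Y$. By Lemma 4.2 it comes from a single tensor $\tilde S\in\operatorname{Sym}^j\mathfrak t^*\otimes\Lambda^3E$, and $\tilde S$ restricts to $S$.

For a general divisor $D=p_1+\dots+p_n$ we obtain
$$\tilde S(\xi_{p_1},\,\cdot\,,\dots,\cdot\,)\wedge p_1\wedge p_2\wedge\dots\wedge p_n=0.$$
The products $p_2\wedge\dots\wedge p_n$ span $\Lambda^{g-4}E$. Hence $\tilde S\in R_j$.

Conversely, the restriction to $\Lambda^3W_D$ of any element of $R_j$ has zero contraction with $\langle D\rangle$ when $D\in Y$ is reduced. This gives uniqueness. ∎

**4.4. Corollary.** *If an admissible function on $B$ vanishes to order $j$ at the fixed point, then its leading term is the restriction of a unique element of $R_j$.*

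*Proof.* We may assume $j\ge1$. Let $D\in Y$, and extend it to a holomorphic family of divisors $D_b$ over $B$. The conditions defining $Y$ are open, so $T_bB\cap\langle D_b\rangle$ and $W_{D_b}$ are vector bundles near the fixed point.

Extend $\xi\in T\cap\langle D\rangle$ and $\theta\in\Lambda^3W_D$ to sections of these bundles. The terms of order $j-1$ in the identity $(\partial_{\xi(b)}\Phi)(\theta(b))=0$ say that the leading term satisfies the hypothesis of Proposition 4.3. ∎

**4.5. Proposition.** *We have $R_j=0$ for $j\ge4$, and*
$$\begin{aligned}
\dim R_0&=\tbinom g3, & \dim R_1&=(g+3)\tbinom{g-1}2,\\
\dim R_2&\le g\tbinom g2+g^2+2g-3, & \dim R_3&\le\tbinom g3+\tbinom{g+1}2+1.
\end{aligned}$$
*The four right hand sides add up to $\dim\mathcal S$.*

*Proof.* View $S\in R_j$ as a symmetric section $S(p_1,\dots,p_j)$ of $(2K)^{\boxtimes j}\otimes\Lambda^3E$ on $C^j$. At a general point its value is divisible by each $p_i$. Four general points of $C$ are linearly independent, so $R_j=0$ for $j\ge4$.

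*The case $j=1$.* The subbundle with fibers $p\wedge\Lambda^2E$ is $K^{-1}\otimes\Lambda^2Q$. Thus $R_1=H^0(K\otimes\Lambda^2Q)$. A section of $\Lambda^2Q^*$ is an element of $\Lambda^2V$ annihilated by every point of $C$, so it is zero. Hence $H^1(K\otimes\Lambda^2Q)=0$. Since $Q$ has rank $g-1$ and degree $2g-2$, Riemann–Roch gives the stated dimension.

*The case $j=2$.* Write $\Sigma=C^{(2)}$, with diagonal $\Delta$. The Abel map embeds $\Sigma$ in the Jacobian. Its tangent space at $p+q$ is the span of $p$ and $q$. Let $N=(E\otimes\mathcal O)/T_\Sigma$ be the normal bundle.

Symmetric sections of $2K\boxtimes2K$ are sections of $K_\Sigma^2(\Delta)$. An element of $R_2$ takes values in the subbundle $\Lambda^2T_\Sigma\otimes N$ of $\Lambda^3E\otimes\mathcal O$. Therefore
$$R_2=H^0(K_\Sigma(\Delta)\otimes N).$$

We have $K_\Sigma(\Delta)|_\Delta=K$, and $N|_\Delta$ is the quotient of $E$ by the tangent lines of the canonical curve. So the restriction of $K_\Sigma(\Delta)\otimes N$ to $\Delta$ is the normal bundle $N_C$ of $C$ in $\mathbb P^{g-1}$. This bundle is a quotient of $Q\otimes K$, and $h^1(Q\otimes K)=h^0(Q^*)=0$. Hence
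$$h^0(N_C)=\chi(N_C)=g^2+3g-4.$$

The sections vanishing on $\Delta$ are computed from
$$0\to\Omega^1_\Sigma\to K_\Sigma\otimes E\to K_\Sigma\otimes N\to0.$$
The map $H^1(\Omega^1_\Sigma)\to H^1(K_\Sigma)\otimes E$ is Serre dual to the cup product $V\otimes H^1(\mathcal O_\Sigma)\to H^1(\Omega^1_\Sigma)$. By [Mac] this cup product is injective, with one-dimensional cokernel. So
$$h^0(K_\Sigma\otimes N)=g\tbinom g2-g+1.$$
Adding the two contributions gives the bound.

*The case $j=3$.* We can write $S=\lambda(p,q,r)\,p\wedge q\wedge r$, where $\lambda$ is an alternating meromorphic section of $K^{\boxtimes3}$. The product $p\wedge q\wedge r$ vanishes to first order along the diagonals. It vanishes on no other divisor, because a general secant is not a trisecant. So $\lambda$ has at most simple poles, along the diagonals.

Its residue $\rho(q,r)$ along $p=q$ is a section of $K\boxtimes K$ with at most a double pole on the diagonal. The residue theorem in the variable $p$ gives $\rho(q,r)=\rho(r,q)$. The coefficient of the double pole is a constant. If that constant is zero, then $\rho$ is holomorphic by symmetry. Hence the possible residues $\rho$ form a space of dimension at most $\binom{g+1}2+1$. If $\rho=0$, then $\lambda\in\Lambda^3V$. This gives the bound.

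The sum of the four expressions is $(4g^3-g)/3+1$. ∎

**4.6. Proof of Theorem 3.6.** Filter $\mathcal S$ by the order of vanishing on $\mathcal T$ at the fixed point. Apply Proposition 3.4 and Corollary 4.4 to an open neighborhood in $\mathcal T$, which is a base with $k=0$. They show that the $j$-th graded piece lies in $R_j$. By Propositions 3.5 and 4.5, it must equal $R_j$ for every $j$.

Let $\Phi$ be admissible on $B$. By Corollary 4.4, we can subtract an element of $\mathcal S$ so as to raise its order of vanishing. After at most four steps the difference vanishes to order at least four. Since $R_j=0$ for $j\ge4$, the difference has no non-zero leading term, so it is identically zero.

Finally, $R_j$ restricts injectively to $T$, by Proposition 4.3. Hence a non-zero element of $\mathcal S$ has non-zero restriction to $B$. ∎

**4.7. Remark.** The bound $k\le g-4$ in Theorem 3.6 is optimal in every genus. Let $P\subset H^*$ be a four-dimensional subspace meeting $V$ in a line $\mathbb C\omega$. The map $\mathfrak t\to E$, $\xi\mapsto\xi\omega$, is onto. So near $C$ the condition $P\cap V_b\ne0$ defines a base of codimension $g-3$, and $\rho(b)=P\cap V_b$ is a submersion from it to $\mathbb P(P)$.

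Let $\Phi_0$ be a non-zero period function obtained from $\Lambda^3P\to\Lambda^3(H^*/V)$. Then $(h\circ\rho)\Phi_0$ is admissible for *every* holomorphic germ $h$. Indeed, let $\xi\in T$ kill $W_D$. Either $\xi\omega=0$, and then $\rho$ is stationary along $\xi$. Or $\xi\omega$ is a non-zero vector in the image of $P$ which annihilates $W_D$, and then $\Phi_0$ vanishes on $\Lambda^3W_D$.

## 5. Analysis of the two Ceresa functions

**5.1. Notation.** Take the data of Theorem 1.5. By Torelli's theorem, $\varphi_b$ is trivial exactly when it acts on integral homology as an integer times a symplectic isomorphism. This condition is independent of $b$, so we may replace $B$ by a subvariety.

The hyperelliptic locus has dimension $2g-1$. We may thus assume that $B$ is smooth, and is locally a base for $\mathcal C$ with $k\le g-4$.

Use $\varphi$ to identify the spaces $H$, $V$, $E$ of the two families. By Lemma 2.6 and Schur's lemma, the monodromy invariants in $H\otimes H$ are $\mathbb C\Theta$. In particular the two intersection forms are proportional.

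For $\xi\in T$, let $\xi'\in H^1(T_{C'})$ be its Kodaira–Spencer class in $\mathcal C'$. The two variations of Hodge structure agree, so $\xi$ and $\xi'$ kill the same forms. Let $F$ and $F'$ be the functions of 2.4 for the two families.

**5.2. Proposition.** *Both $\Phi_{\mathcal C}$ and $\Phi_{\mathcal C'}$ lie in $\mathbb C\Phi_\Theta+\mathcal P$, restricted to $B$.*

*Proof.* Let $D$ be a divisor on $C$ and let $\xi\in T\cap\langle D\rangle$. The forms in $W_D$ have stationary periods along $\xi$. So on $\Lambda^3W_D$ the derivative $\partial_\xi\Phi_{\mathcal C'}$ equals $\partial_\xi F'$, and this vanishes by Lemma 2.5(1). Thus $\Phi_{\mathcal C'}$ is admissible *with respect to $\mathcal C$*.

By Theorem 3.6 it is the restriction of a unique element of $\mathcal S$, and this identity continues analytically over the universal cover of $B$. Continuation along a loop changes $\Phi_{\mathcal C'}$ by a period function, by 2.4. So its class in $\mathcal S/\mathcal P\cong\mathfrak g$ is monodromy invariant, and is therefore a multiple of $\Theta$.

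The same argument applies to $\Phi_{\mathcal C}$. ∎

**5.3. Lemma.** *Let $G$ be a smooth $\Lambda^3H$-valued function on an open subset of $B$. Suppose that $G$, and $\partial_\xi G$ for all $\xi\in T$, vanish on $\Lambda^3V$ at every point. If $\xi\in T$ kills independent forms $\alpha,\beta$, and $\sigma\in H^*$ is orthogonal to both, then*
$$(\partial_\xi G)(\alpha\wedge\beta\wedge\sigma)=0.$$

*Proof.* The function $G$ induces a functional $\Psi$ on $\Lambda^2V\otimes(H^*/V)$, that is, a linear map $\Psi:E\to\Lambda^2E$. Define $S\in\mathfrak t^*\otimes\Lambda^3E$ by
$$S(\xi)(\alpha_1,\alpha_2,\alpha_3)=\sum_{\text{cyclic}}\Psi(\xi\alpha_1)(\alpha_2,\alpha_3).$$
Then $S(\xi_p)=p\wedge\Psi(p)$, so $S\in R_1$. Differentiating the identity $G|_{\Lambda^3V}=0$ shows that $S$ vanishes on $T$. By the uniqueness in Proposition 4.3, $S=0$.

Thus $\Psi(p)\in p\wedge E$ for all $p\in C$, so $\Psi$ is a section of $Q$. Since $H^0(Q)=E$, there is $e_0\in E$ with $\Psi(e)=e\wedge e_0$ for all $e\in E$. Consequently, at every point,
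$$G(\alpha\wedge\beta\wedge\sigma)=0\quad\text{whenever }\alpha,\beta\in V\text{ and }\sigma\perp\alpha,\beta.\tag{3}$$

Now extend the given $\alpha,\beta$ to holomorphic sections of $V$ with periods stationary along $\xi$. Extend $\sigma$ to a holomorphic section orthogonal to them. Then $\partial_\xi\sigma$ is also orthogonal to $\alpha$ and $\beta$. Differentiating (3) gives the claim. ∎

**5.4. Corollary.** *Locally on $B$ there are constants $\kappa\in\mathbb C$ and $c\in\Lambda^3H$ such that $G=F'-\kappa F-c$ satisfies the hypotheses of Lemma 5.3.*

*Proof.* By Proposition 5.2 and Lemma 2.5(1), it suffices to show that $\Phi_{\mathcal C}$ is not a period function on $B$. If it were, Lemma 5.3 would apply to $F$ minus a constant.

Choose a pencil $W\subset V$ without base points on $C$. Since $\dim(W\cdot V)\le2g-1<\dim T$, some non-zero $\xi\in T$ kills $W$. By Lemmas 5.3 and 2.5, its adjoint form lies in $W$. This contradicts Lemma 2.3(2). ∎

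**5.5. Proposition.** *For every $b\in B$, the canonical images of $C_b$ and $C'_b$ in $\mathbb P(E)$ coincide.*

*Proof.* Suppose not. Let $D$ be a general divisor of degree $g-2$ on $C$. By Lemma 2.7, the pencil $W_D=\mathbb C\alpha+\mathbb C\beta$ has no base points on $C'$.

Since $\dim\langle D\rangle=g-2>k$, there is a non-zero $\xi\in T\cap\langle D\rangle$. By Lemmas 2.3(1) and 2.5,
$$(\partial_\xi F)(\alpha\wedge\beta\wedge\sigma)=0\quad\text{for all }\sigma\perp\alpha,\beta.$$
By Corollary 5.4 and Lemma 5.3, the same holds for $F'$. Orthogonality has the same meaning on the two curves, so Lemma 2.5 applied to $\mathcal C'$ gives $a_{\xi'}(\alpha,\beta)\in W_D$.

By Lemma 2.3(2), $\xi'=0$. Then $\xi$ kills all of $V$, so $\xi=0$, a contradiction. ∎

**5.6. Proof of Theorem 1.5.** By Proposition 5.5, the canonical maps identify both families with the same subvariety of the bundle $\mathbb P(E)$ over $B$. This gives an isomorphism $f:\mathcal C\to\mathcal C'$ over $B$.

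The endomorphism $f_*^{-1}\circ\varphi$ of $\operatorname{Jac}(\mathcal C)$ commutes with monodromy. By Lemma 2.6 it acts on $H$ as a scalar. It preserves the integral lattice, so this scalar is an integer $n$, and $\varphi=nf_*$. ∎

**5.7. Proof of Corollary 1.6.** For (1), the triples $(C,C',\varphi)$ are parametrized by countably many irreducible algebraic families. By Theorem 1.5, a family containing a non-trivial isogeny has at most $2g$ moduli. So the given very general curve occurs in no such family.

For (2), apply Lemma 2.6 to a subvariety chosen as in 5.1. The common representation is irreducible, so the invariant part of $\operatorname{Hom}(H_1(C,\mathbb Q),H_1(C',\mathbb Q))$ is one-dimensional. By the theorem of the fixed part it is a Hodge structure of weight zero, hence of type $(0,0)$. An integral generator defines an isogeny over the base, and Theorem 1.5 applies. ∎
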